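# The sparsity order of almost every graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all ranks of extreme rays of the cone of positive semidefinite matrices with a given sparsity pattern, for almost every pattern. If a large quasirandom graph has $N$ nonedges, these ranks are exactly the integers $k\ge1$ with $\binom{k+1}2\le N+1$. The same proof gives the exact maximum likelihood threshold of these graphs and their exact generic rigidity rank in every dimension. We also treat all graphs of large minimum degree, prove the Krivelevich–Lew–Michaeli conjecture on the rigidity of $G(n,p)$, and show that computing the sparsity order is NP-hard.

## 1. Introduction

Let $G$ be a graph on a set $V$ of $n$ vertices, with $m$ edges. Let $F$ be its set of nonedges and $N=|F|$. Let $\mathcal P_G$ be the cone of real positive semidefinite matrices that vanish on $F$. An *extreme rank* of $G$ is the rank of a matrix spanning an extreme ray of $\mathcal P_G$. The largest one is the *sparsity order* $\operatorname{ord}(G)$. The extreme rays are the irreducible obstructions to positive semidefinite matrix completion.

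### Previous results

Agler, Helton, McCullough and Rodman [1] proved that
$$\operatorname{ord}(G)\le k(G):=\max\Big\{k:\tbinom{k+1}2\le N+1\Big\}.$$
They also showed that the graphs of order one are the chordal graphs, and that the cycle $C_{k+2}$ has order $k$. Later work treated clique sums [13], complete bipartite graphs [9], small extremal patterns [12] and graphs of order two [20]. Solus, Uhler and Yoshida [23] determined the extreme ranks of series-parallel graphs, and pointed out how few graphs have known extreme ranks. To my knowledge, neither the order of a typical graph nor the complexity of computing the order was known.

Two other problems concern the same space of matrices.

The *maximum likelihood threshold* $\operatorname{mlt}(G)$ is the least number of samples for which the maximum likelihood estimator of the Gaussian graphical model on $G$ exists almost surely. It is at most the *generic completion rank* $\operatorname{gcr}(G)$ [24], and can be much smaller [4]. Bounds for random graphs were given in [3].

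A graph that is generically rigid in $\mathbb R^d$ (*$d$-rigid*), with $d<n$, has at least
$$\mu(n,d):=dn-\tbinom{d+1}2$$
edges. Krivelevich, Lew and Michaeli made two conjectures about when this count suffices.

- **Random graphs [16].** If $np/\log n\to\infty$, then with high probability $G(n,p)$ is $d$-rigid for $d=(1-o(1))(1-\sqrt{1-p})n$. Peled and Peleg [22] proved this for $p=o(n^{-1/2})$. For larger $p$, and for pseudorandom graphs, rigidity was known up to a constant factor in $d$ [15, 18, 19].
- **Minimum degree [17].** If $\delta(G)\ge\max\{(n+d)/2-1,\ 2d-d(d+1)/n\}$, then $G$ is $d$-rigid. Jordán, Liu and Villányi [15] proved this for $d\le n/29$. Haslegrave, Michaeli and Nixon [11] showed that the count suffices when the complement has maximum degree at most two and no triangle or square component.

### New results

Fix $p\in(0,1)$. Call a sequence of graphs with $n\to\infty$ *quasirandom* if all degrees are uniformly $pn+o(n)$, and all but $o(n^2)$ pairs of vertices have $p^2n+o(n)$ common neighbours. Examples are the Paley graphs and, with high probability, $G(n,p)$.

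**Theorem 1.** *Every sufficiently large member $G$ of a quasirandom sequence has the following properties.*

*(a) The extreme ranks of $G$ are exactly $1,2,\dots,k(G)$. In particular,*
$$\operatorname{ord}(G)=\Big\lfloor\tfrac12\big(\sqrt{8N+9}-1\big)\Big\rfloor .$$

*(b) $\operatorname{mlt}(G)=\operatorname{gcr}(G)=n-\big\lfloor\frac12(\sqrt{8N+1}-1)\big\rfloor$.*

*(c) For every $1\le d<n$, the generic rigidity matrix of $G$ in $\mathbb R^d$ has rank $\min\{m,\mu(n,d)\}$.*

These formulas have no error term. Taking $p=1/2$, they hold for almost every graph.

**Theorem 2.** *Let $G$ be any graph, and let $\Delta$ be the maximum degree of its complement.*

*(a) Every $k$ with $3\Delta+3\le k\le k(G)$ is an extreme rank of $G$.*

*(b) If $\delta(G)\ge(n+d)/2$, then $G$ is $d$-rigid if and only if $m\ge\mu(n,d)$.*

Part (b) proves the minimum degree conjecture with its first bound increased by one. For $d>n/2$ it proves the conjecture exactly, since the second bound then forces $\delta(G)\ge (n+d)/2$ unless $G$ is complete.

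**Theorem 3.** *Let $p\to0$, let $np/\log n\to\infty$, and fix $\varepsilon\in(0,1)$. With high probability, $G(n,p)$ is $d$-rigid for $d=\lfloor(1-\varepsilon)np/2\rfloor$, and both its $\operatorname{mlt}$ and its $\operatorname{gcr}$ are $(\frac12+o(1))np$.*

Theorems 1(c) and 3, with monotonicity when $p\to1$, prove the random graph conjecture in full. We do not determine the sparsity order of $G(n,p)$ when $p\to0$.

**Theorem 4.** *Computing $\operatorname{ord}(G)$ is NP-hard.*

### Method

We show that a failure of the dimension count produces a large family of singular orthogonal representations of lower rank. We then bound the dimension of such families by studying the subspace in which each single vector can move.

The duality between rigidity and symmetric tensors appears in [5], and the use of orthogonal representations as positive semidefinite stresses in [8]. Lemma 5 adapts a differentiation argument of Connelly [7]. The averaging in Section 6 is in the spirit of [15, 25].

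## 2. Reduction to a dimension bound

Write $F(a)$ for the set of non-neighbours of $a$, and $\Gamma(a)=V\setminus F(a)$ for its closed neighbourhood. Let $\Delta=\max_a|F(a)|$, and let $N(A)$ be the number of nonedges inside $A\subseteq V$. Let $\mathcal Z$ be the space of symmetric matrices supported on $F$. Orthogonality always refers to the bilinear form $x^Ty$, over any field.

For a real $k\times n$ matrix $u$ with columns $u_a$, put
$$W(u)=\{B=B^T: u_a^TBu_b=0\text{ for all }ab\in F\},\qquad R(u)=\{Z\in\mathcal Z:uZu^T=0\}.$$
The space $R(u)$ consists of the linear relations among the equations defining $W(u)$. Hence
$$\dim W(u)-\dim R(u)=\tbinom{k+1}2-N. \tag{1}$$
If $u$ has rank $k$, then $B\mapsto u^TBu$ identifies $W(u)$ with the symmetric matrices that vanish on $F$ and annihilate $\ker u$. Let $s_k$ be the generic, or minimum, value of $\dim W(u)$, with $s_0=0$. We use three standard facts.

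- **(S1)** If $u$ has rank $k$ and $u^Tu\in\mathcal P_G$, then $u^Tu$ is extreme if and only if $\dim W(u)=1$ [1]. Padding with zeros shows that extreme ranks of induced subgraphs are extreme ranks of $G$.
- **(S2)** We have $\operatorname{gcr}(G)\le n-k$ if and only if $s_k=0$. The maximum likelihood estimator exists if and only if no nonzero element of $\mathcal P_G$ annihilates the samples [4, 10, 24].
- **(S3)** For $k=n-d-1$, the generic rigidity matrix in $\mathbb R^d$ has rank $m-s_k$. Indeed, stress matrices are the symmetric matrices that vanish on $F$ and annihilate $\mathbf 1$ and the $d$ coordinate vectors. A diagonal rescaling takes a generic $(d+1)$-dimensional subspace to one containing $\mathbf 1$. The graph is $d$-rigid if and only if this rank equals $\mu(n,d)=\binom n2-\binom{k+1}2$ [2].

An $r\times n$ matrix $w$ is a *representation* if $w_a\perp w_b$ for all $ab\in F$. Call a matrix $w$ *regular* if $wZ\ne0$ for all nonzero $Z\in\mathcal Z$. The gradients of the $N$ equations $w_a^Tw_b=0$ span $w\mathcal Z$, so regularity says that they are independent.

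A $k\times n$ matrix is in *general position* if any $k$ columns are independent. If $\Delta\le k\le n$, such a matrix is regular. Lovász, Saks and Schrijver [21] proved that $G$ has a general position representation in $\mathbb R^k$ if and only if it is $(n-k)$-connected.

**Lemma 5.** *Let $\mathcal U\subseteq\mathbb R^{k\times n}$ be a submanifold on which $\dim W$ is constant. If $u\in\mathcal U$, $B\in W(u)$ and $Z\in R(u)$, then $BuZ$ is normal to $\mathcal U$ at $u$.*

*Proof.* By (1), $\dim R$ is constant too. So along any curve $u(t)$ in $\mathcal U$ through $u$, we can extend $Z$ smoothly to $Z(t)\in R(u(t))$. Differentiate $uZu^T=0$ at $t=0$ and take the trace against $B$. The term $\operatorname{tr}(Bu\dot Zu^T)$ vanishes because $\dot Z\in\mathcal Z$. What remains is $2\operatorname{tr}(\dot u^TBuZ)=0$. ∎

Fix $k$ with $\Delta\le k\le n$. For $1\le r<k$, let $\mathcal Y_r$ be the locally closed set of representations in $\mathbb C^r$ that are *not* regular and in which any $k$ columns span $\mathbb C^r$. Put
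$$e_r=\dim\mathcal Y_r-(rn-N),$$
with $e_r=-\infty$ if $\mathcal Y_r$ is empty.

**Proposition 6.**

*(i) If $e_r\le\binom{k-r+1}2$ for all $1\le r<k$, then $s_k=\max\{0,\binom{k+1}2-N\}$.*

*(ii) If $G$ is $(n-k)$-connected and $e_r<\binom{k-r+1}2-1$ for all $1\le r<k$, then some general position representation $u$ in $\mathbb R^k$ satisfies*
$$\dim W(u)=\max\Big\{1,\tbinom{k+1}2-N\Big\}. \tag{2}$$

*Proof.* Put $M=kn-N-\binom k2$. Let $\mathcal D_r$ be the set of complex pairs $(K,Y)$ such that:

- $K$ is the kernel of a general position $k\times n$ matrix;
- $Y$ is symmetric of rank $r$, vanishes on $F$, and annihilates $K$;
- $YZ=0$ for some nonzero $Z\in\mathcal Z$.

The factorizations $Y=w^Tw$ with $w$ of size $r\times n$ form a family of dimension $\binom r2$. Each such $w$ lies in $\mathcal Y_r$, because $wZ=0$ and $wK=0$. Given $Y$, the subspace $K\subseteq\ker Y$ has at most $(n-k)(k-r)$ parameters. Thus
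$$\dim\mathcal D_r\le\dim\mathcal Y_r-\tbinom r2+(n-k)(k-r)=M+e_r-\tbinom{k-r+1}2. \tag{3}$$

Call a real pair $(u,B)$ *degenerate* if $u$ is in general position, $0\ne B\in W(u)$, and $BuZ=0$ for some nonzero $Z\in\mathcal Z$. Then $B$ is singular, since $uZ\ne0$. So
$$\pi(u,B):=(\ker u,\ u^TBu)$$
lies in some $\mathcal D_r$ with $1\le r<k$. A semialgebraic set of real points of $\mathcal D_r$ has dimension at most the complex dimension of $\mathcal D_r$.

(i) Let $\mathcal U$ be the open set of general position matrices with $\dim W=s_k$. If the conclusion fails, then by (1) both $W$ and $R$ are nonzero on $\mathcal U$. By Lemma 5, every pair with $u\in\mathcal U$ and $0\neq B\in W(u)$ is degenerate. The image of these pairs under $\pi$ has dimension
$$k(n-k)+s_k=M+\dim R>M.$$
This contradicts (3).

(ii) The real general position representations form a nonempty manifold of dimension $kn-N$, with normal space $u\mathcal Z$ at $u$. Let $\mathcal U$ be its open subset on which $\dim W$ takes its least value $s$. If (2) fails, then $s\ge2$ and $R\neq0$ on $\mathcal U$.

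Take $u\in\mathcal U$, $B\in W(u)$ and $Z\in R(u)$. Lemma 5 gives $BuZ=uZ'$ with $Z'\in\mathcal Z$. Then $uZ'u^T=BuZu^T=0$, so $Z'\in R(u)$. Hence left multiplication by $B$ is a self-adjoint operator on the nonzero space $uR(u)$, and it has a real eigenvalue $\lambda$ there. If $B$ is not scalar, $(u,B-\lambda I)$ is degenerate.

The degenerate pairs over $\mathcal U$ therefore have dimension at least $kn-N+s-1$. In a fibre of $\pi$ on these pairs, $u$ can only change to $gu$ with $g$ invertible and $g^Tg\in W(u)$, and $B$ is then determined. So the fibres have dimension at most $s+\binom k2$. The image has dimension at least $M-1$, contradicting (3). ∎

## 3. The subspace in which a vector moves

Suppose $\mathcal Y_r$ is nonempty. Let $\Omega$ be the function field of a component of largest dimension, and let $w\in\Omega^{r\times n}$ be its generic point. For $A\subseteq V$, let $w_A$ be the corresponding submatrix, $\langle A\rangle\subseteq\Omega^r$ its column span, and $\mathbb K_A$ the field generated over $\mathbb C$ by its entries. Then $\dim\mathcal Y_r=\operatorname{trdeg}\mathbb K_V$.

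Define $U_b(A)$ to be the smallest subspace of $\Omega^r$ that contains $w_b$ and is defined over $\mathbb K_A$. Three properties follow from the definition:

- **(U1)** $\operatorname{trdeg}(\mathbb K_{A\cup\{b\}}/\mathbb K_A)\le\dim U_b(A)$.
- **(U2)** $U_b(A)\perp\langle A\cap F(b)\rangle$.
- **(U3)** If $T\subseteq A$ and $w_b\in\langle T\rangle$, then $U_b(A)\subseteq\langle T\rangle$.

The Jacobian criterion gives a fourth:

- **(U4)** If $w_A$ is regular for $G[A]$, then $\operatorname{trdeg}\mathbb K_A\le r|A|-N(A)$.

**Lemma 7.** *Suppose $\langle A\rangle=\Omega^r$. For every subspace $S\subseteq\Omega^r$ there is $I\subseteq A$ with $|I|=\dim S$ such that*
$$\dim(S\cap U)\le|I\cap\Gamma(a)|$$
*for every vertex $a$ and every subspace $U\perp\langle A\cap F(a)\rangle$.*

*Proof.* Choose $I$ so that the functionals $x\mapsto w_i^Tx$, $i\in I$, form a basis of $S^*$. Those with $i\in F(a)$ vanish on $U$. ∎

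## 4. Quasirandom graphs

Put $q=1-p$ and $c=1-\sqrt q$. The proof depends on the strict inequality
$$c=\frac{p}{1+\sqrt q}>\frac p2. \tag{4}$$

Let $\xi_a=\mathbf 1_{\Gamma(a)}-p\mathbf 1\in\mathbb R^V$. All but $o(n^2)$ pairs $a,b$ satisfy $\xi_a^T\xi_b=o(n)$, uniformly. Call these pairs *typical*. Cauchy–Schwarz gives, uniformly in $S,T\subseteq V$,
$$|\{(a,b)\in S\times T:ab\in F\}|=q|S||T|+o(n^2). \tag{5}$$
By induction from (5), for fixed $t$, all but $o(n^t)$ $t$-tuples of vertices have $(q^t+o(1))n$ common non-neighbours.

**Proposition 8.** *In a quasirandom sequence, let $k$ satisfy $|\binom{k+1}2-N|\le 2n$. For large $n$, some general position representation in $\mathbb R^k$ satisfies (2).*

*Proof.* We have $k=(\sqrt q+o(1))n$ and $\Delta=(q+o(1))n$, so $k-\Delta$ is of order $n$.

If $G$ were not $(n-k)$-connected, there would be disjoint nonempty sets $S,T$ with no edge between them and $|S|+|T|>k$. Each has size at most $\Delta$, hence at least $k-\Delta$. This contradicts (5).

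By Proposition 6(ii), it remains to prove $e_r<\binom{k-r+1}2-1$ for all $1\le r<k$. Equivalently, we need
$$\dim\mathcal Y_r<r(n-k)+\tbinom r2+\tbinom{k+1}2-N-1=(c+o(1))rn+\tfrac12r^2+O(n). \tag{6}$$
Suppose this fails for some $r=r(n)$ along a subsequence. Passing to a further subsequence, we are in one of three cases. Let $w$ be as in Section 3.

**Case 1: $r$ is constant.** Any $k$ columns of $w$ span. So each nonzero vector is non-orthogonal to more than $n-k$ columns. In particular, $T_0=\{b:w_b\ne0\}$ has size of order $n$.

Given $T_i\subseteq T_0$ of size of order $n$, choose $b\in T_i$. By (5), among the more than $n-k$ vertices $a$ with $w_a^Tw_b\ne0$, one satisfies $|T_i\cap F(a)|\ge q|T_i|/2$. Put $T_{i+1}=T_i\cap F(a)$. Then $\langle T_{i+1}\rangle\subsetneq\langle T_i\rangle$, since only the first space is orthogonal to $w_a$. After $r$ steps we have a nonempty subset of $T_0$ with zero span, a contradiction.

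**Case 2: $r\to\infty$ and $r=o(n)$.** Given $A\subseteq V$, call an ordered nonedge $(a,b)$ *bad* if $w_b\notin\langle A\cap F(a)\rangle$. We first find a spanning set $A$ of size $o(n)$ with $o(n^2)$ bad pairs.

Put each vertex in $A$ independently with probability $\eta=\sqrt{r/n}$. Fix $a$. For $b\in F(a)$, let $E_b$ be the event $w_b\notin\langle (A\cap F(a))\setminus\{b\}\rangle$. It is independent of the event $b\in A$. The vectors $w_b$ for which both events hold are linearly independent, so $\eta\sum_b\Pr(E_b)\le r$. The expected number of bad pairs is therefore at most $nr/\eta=\eta n^2$. By Markov's inequality, some $A$ has size at most $3\eta n$ and at most $3\eta n^2$ bad pairs. Add at most $r$ vertices to make $\langle A\rangle=\Omega^r$.

Write $U_a=U_a(A)$, and let $\bar u$ be the average of $\dim U_a$ over $V$. By (U1),
$$\dim\mathcal Y_r\le r|A|+n\bar u. \tag{7}$$
If a nonedge $(a,b)$ is not bad, then $U_a\perp U_b$ by (U2) and (U3).

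Fix $t$. Choose $a_1,\dots,a_t$ independently and uniformly from $V$, and put $S_i=U_{a_1}+\dots+U_{a_i}$, with $S_0=0$. We claim that
$$\mathbb E\dim S_t\le(\tfrac12+o(1))r. \tag{8}$$
To see this, choose a pair of $t$-tuples $(a_i),(b_j)$ uniformly subject to $a_ib_j\in F$ for all $i,j$. By the remark after (5), there are $(q^{t^2}+o(1))n^{2t}$ choices, and each of the two tuples is within $o(1)$ of uniform in total variation. With probability $1-o(1)$, no $(a_i,b_j)$ is bad. In that event $\sum U_{a_i}\perp\sum U_{b_j}$, so the two dimensions add to at most $r$. This proves (8).

For any subspace $S$, Lemma 7 and the degree condition show that the average of $\dim(S\cap U_a)$ over $a\in V$ is at most $(p+o(1))\dim S$. Hence, for $i<t$,
$$\mathbb E(\dim S_{i+1}-\dim S_i)\ge\bar u-(p+o(1))\,\mathbb E\dim S_t .$$
The left sides sum to at most $r$. With (8), this gives $\bar u\le(p/2+1/t+o(1))r$. By (4), we may choose $t$ with $p/2+1/t<c$. Since $r\to\infty$, (7) then implies (6), a contradiction.

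**Case 3: $r/n\to\rho\in(0,\sqrt q\,]$.** Fix $\alpha$ with $p/2<\alpha<c$.

*Claim. For large $n$, if $\langle A\rangle=\Omega^r$ and $w_A$ is not regular for $G[A]$, then some $b\in A$ satisfies $w_b\in\langle A\setminus\{b\}\rangle$ and $\dim U_b(A\setminus\{b\})<\alpha r$.*

Take a nonzero symmetric $Z$, supported on the nonedges in $A$, with $w_AZ=0$. Let $H$ be its support graph, without isolated vertices. Write $U_b=U_b(A\setminus\{b\})$. If $ab$ is an edge of $H$, then column $a$ of $Z$ expresses $w_b$ in terms of the other $H$-neighbours of $a$. By (U2) and (U3),
$$U_a\perp U_b,\qquad \dim U_b<\deg_H(a).$$

Suppose $\dim U_b\ge\alpha r$ for every vertex $b$ of $H$. Then $H$ has minimum degree above $\alpha r$. So it has at least $\gamma n^2$ ordered adjacent pairs, where $\gamma=(\alpha\rho)^2/2$.

Fix $t$. Two applications of Jensen's inequality give at least $\gamma^{t^2}n^{2t}$ pairs of $t$-tuples $(a_i),(b_j)$ with every $a_ib_j$ in $H$. For large $n$, we can choose one in which all pairs within each tuple are typical. The spaces $\sum U_{a_i}$ and $\sum U_{b_j}$ are orthogonal. So one of them, say $S=\sum U_{a_i}$, has dimension at most $r/2$. With $I$ from Lemma 7,
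$$t\alpha r\le\sum_i|I\cap\Gamma(a_i)|=tp|I|+\mathbf 1_I^T\sum_i\xi_{a_i}\le\frac{tpr}2+\sqrt n\,\sqrt{tn+o(n)} .$$
Thus $(\alpha-p/2)\rho\le t^{-1/2}+o(1)$, which is false if $t$ was chosen large enough. All estimates are uniform in $A$, so the claim follows.

Start from $V$, and delete vertices supplied by the claim until the remaining representation $w_A$ is regular. Each deletion preserves the span. At least one occurs, since $w$ is not regular. By (U1) and (U4),
$$\dim\mathcal Y_r\le r|A|-N(A)+\alpha r(n-|A|),\qquad A\ne V. \tag{9}$$

Suppose first that $\rho=\sqrt q$. Then $(1-\alpha)r>\Delta$ for large $n$. Since $N-N(A)\le\Delta(n-|A|)$, (9) gives $\dim\mathcal Y_r<rn-N$. So $e_r<0\le\binom{k-r+1}2-1$, a contradiction.

Now suppose $\rho<\sqrt q$, and put $x=|A|/n$. By (5), $N(A)=qx^2n^2/2+o(n^2)$. The right side of (6) minus the right side of (9) is therefore
$$\Big[\tfrac12(\rho-\sqrt q\,x)^2+(c-\alpha)\rho(1-x)+o(1)\Big]n^2 .$$
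The two nonnegative terms have no common zero with $x\in[0,1]$. So (6) holds for large $n$, a final contradiction. ∎

### Proof of Theorem 1

**(a)** Suppose that along a subsequence some $k=k(n)\le k(G)$ is not an extreme rank. We may assume that $k$ is constant or tends to infinity.

If $k$ is constant, then $G$ eventually contains an induced $C_{k+2}$, since quasirandom graphs contain every fixed graph as an induced subgraph [6]. This contradicts (S1).

If $k\to\infty$, order $V$ at random. For the initial segment of length $s$, consider the normalized degrees and codegrees of its vertices, and its proportion of atypical pairs. By the Azuma–Hoeffding inequality, all of these are within $s^{-1/4}$ of their values in $G$, except with probability $O(s^2e^{-\beta\sqrt s})$ for an absolute constant $\beta>0$. The sum of these probabilities over $s\ge k$ tends to zero. Fix an order that is good for every $s\ge k$.

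Let $A$ be the shortest initial segment with $N(A)\ge\binom{k+1}2-1$. Then $|A|\ge k$, the graphs $G[A]$ are quasirandom, and $N(A)\le\binom{k+1}2+|A|$. Proposition 8 gives a rank $k$ representation of $G[A]$ with $\dim W=1$. This again contradicts (S1).

**(b), (c)** Let $\ell$ be the largest integer with $\binom{\ell+1}2\le N$.

For $k=\ell+1$, Proposition 8 and (1) give a general position representation $u$ with $R(u)=0$. The equations defining $W$ are then independent near $u$. So $W(u')$ contains a matrix near $I$ for every $k\times n$ matrix $u'$ near $u$. By (S2), $\operatorname{mlt}(G)\ge n-\ell$. Padding $u$ with zero rows preserves $R(u)=0$, so $s_k=\binom{k+1}2-N$ for all $k>\ell$.

For $k=\ell$, Proposition 8 gives a general position representation $u$ with $\dim W(u)=1$. By (1), there is a nonzero $Z\in R(u)$. If $s_\ell\ne0$, then $\dim W=1$ on a full neighbourhood of $u$. Lemma 5 with $B=I$ would give $uZ=0$, contradicting regularity. So $s_\ell=0$, and hence $s_k=0$ for all $k\le\ell$.

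Now (S2) and $\operatorname{mlt}\le\operatorname{gcr}$ give (b), and (S3) gives (c). ∎

## 5. Graphs of large minimum degree

Theorem 2 is trivial for complete graphs. In this section, $\Delta\ge1$ may be any integer upper bound on the sizes $|F(a)|$.

**Lemma 9.** *If $r\ge2\Delta$, then $e_r<0$. If $r<2\Delta$, then*
$$e_r\le\frac{N\Delta}{\Delta+1}\Big(1-\frac{r-1}{2\Delta}\Big)^2 .$$

*Proof.* Let $w$ be as in Section 3. Suppose $r\ge 2\Delta$. Whenever $w_A$ is not regular, some $w_b$ with $b\in A$ is spanned by at most $\Delta-1$ other columns of $w_A$. Then $\dim U_b(A\setminus\{b\})\le\Delta-1$. Deleting such vertices until the rest is regular gives, for some $A\ne V$,
$$\dim\mathcal Y_r\le r|A|-N(A)+(\Delta-1)(n-|A|)<rn-N .$$

Now suppose $h:=r/2<\Delta$. For integers $0\le y\le\Delta$, let $\varphi(y)=(h-y)_+$, and let $g(y)$ be the average of $\varphi(y),\dots,\varphi(\Delta)$. Put $\theta(y)=g(y)-g(y+1)\ge0$ for $y<\Delta$, and $\theta(\Delta)=0$. Then
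$$\varphi(y)=g(y)+(\Delta-y)\theta(y). \tag{10}$$
With $\sigma=\sum_{i=0}^\Delta(i-h)_+$, direct computation gives
$$\theta(y)=\frac12-\frac{\sigma}{(\Delta-y)(\Delta-y+1)}\quad(y<h),\qquad\theta(y)=0\quad(y\ge h).$$
So $\theta$ is nonincreasing. Subtract (10) at $y$ from (10) at $0$, and use $\theta(y)\le\theta(0)$. For $y\le D\le\Delta$ we obtain
$$\min\{y,h\}\ge D\theta(0)+\sum_{i<y}\theta(i)-(D-y)\theta(y). \tag{11}$$

Order the vertices greedily. If $A$ is the set already chosen, choose next a vertex $v$ maximizing $\dim\langle A\cap F(v)\rangle$. Let $y_v$ be this dimension, and let $\gamma_v=\dim U_v(A)$. By (U1) and (U2),
$$\dim\mathcal Y_r\le\sum_v\gamma_v,\qquad\gamma_v\le r-y_v .$$

Orient each nonedge $b\to v$ from its earlier end. Give it the label $i=\dim\langle A\cap F(v)\rangle$, where $A$ is the set of vertices before $b$. Then $i\le y_v$, and the greedy rule gives $i\le y_b$. Call the nonedge *useful* if $w_b\notin\langle A\cap F(v)\rangle$, and *wasted* otherwise. The useful nonedges entering $v$ have labels $0,\dots,y_v-1$. A wasted nonedge satisfies $\gamma_b\le i$, by (U3).

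Sum (11) over $v$, with $y=y_v$ and $D=|F(v)|$. To the last two terms, a useful nonedge contributes $\theta(i)-\theta(y_b)\ge0$, and a wasted one contributes $-\theta(y_b)-\theta(y_v)$. Therefore
$$2N\theta(0)\le\sum_b\Big[\min\{y_b,h\}+\sum_{b\to v\text{ wasted}}\big(\theta(y_b)+\theta(y_v)\big)\Big]. \tag{12}$$

We show that each bracket is at most $r-\gamma_b$. This is clear if no wasted nonedge leaves $b$. Otherwise $\gamma_b\le\min\{y_b,r-y_b\}\le h$, and $\gamma_b\le y_v$ for each wasted $b\to v$. At most $\Delta-y_b\le\Delta-\gamma_b$ nonedges leave $b$. By (10), the inner sum is at most $\varphi(y_b)+\varphi(\gamma_b)$. So the bracket is at most $h+(h-\gamma_b)=r-\gamma_b$.

It follows from (12) that $\dim\mathcal Y_r\le rn-2N\theta(0)$. Thus $e_r\le2\sigma N/(\Delta(\Delta+1))$. Finally, $2\sigma\le(\Delta-h+\frac12)^2$. ∎

### Proof of Theorem 2

Write $y=r-1$. By Lemma 9, the inequalities in Proposition 6 need checking only for $r<2\Delta$.

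**(a)** Delete vertices one at a time until $\binom{k+1}2-1\le N\le\binom{k+1}2+\Delta$. The remaining graph is $(n-k)$-connected, because two disjoint nonempty sets with no edge between them have total size at most $2\Delta\le k$. Since $\Delta+1\le k/3$,
$$\frac{N\Delta}{\Delta+1}\le\Big(\frac{k(k+1)}2+\frac k3\Big)\Big(1-\frac3k\Big)<\frac{(k-2)(k+1)}2 .$$
As $2\Delta\le k-2$, Lemma 9 gives
$$e_r<\tfrac12(k-2-y)(k+1-y)=\tbinom{k-r+1}2-1.$$
Apply Proposition 6(ii) and (S1).

**(b)** The edge count is necessary by (S3). For sufficiency, put $k=n-d-1$. The hypotheses say that $2\Delta\le k-1$ and $N\le\binom{k+1}2$. Hence $N\Delta/(\Delta+1)\le k(k-1)/2$, and Lemma 9 gives
$$e_r\le\tfrac12(k-1-y)(k-y)=\tbinom{k-r+1}2.$$
Apply Proposition 6(i) and (S3). ∎

## 6. Sparse random graphs: proof of Theorem 3

Fix $\eta>0$ much smaller than $\varepsilon$. Let $G_i$ be the graph induced on the first $i$ vertices, $m_i$ its number of edges, and $D_i=m_i-m_{i-1}$. By Chernoff's bound, with high probability $|D_i-pi|\le\eta np$ for all $i$. Condition on such a sequence $(D_i)$. The sets of earlier neighbours are then independent uniform subsets of these sizes.

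Let $s(i,d)$ be the expected dimension of the generic stress space of $G_i$ in $\mathbb R^d$, with $s(i,0)=m_i$.

Join a new vertex to a uniform $D$-subset of a fixed graph. The expected dimension of the stress space is convex in $D$, because matroid nullity is supermodular. For $D\le d$, the stress space is unchanged. When the new vertex is joined to everything, the dimension equals that of the old graph in $\mathbb R^{d-1}$, by Whiteley's coning theorem [26]. So for $d\ge1$,
$$s(i,d)\le(1-\lambda)\,s(i-1,d)+\lambda\,s(i-1,d-1), \tag{13}$$
where $\lambda=(D_i-d)/(i-1-d)$ if $D_i>d$, and $\lambda=0$ otherwise.

Run a Markov chain downwards from $d_n=d$, until $d_i=0$ or $i=1$. With the probability $\lambda$ belonging to $(i,d_i)$, set $d_{i-1}=d_i-1$ and $X_i=i-1$. Otherwise set $d_{i-1}=d_i$ and $X_i=\min\{D_i,d_i\}$. For any stopping index $\tau$, (13) gives $s(n,d)\le\mathbb E\,s(\tau,d_\tau)$. Telescoping gives
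$$\mu(n,d)-\mu(\tau,d_\tau)=\sum_{i>\tau}X_i+\sum_{i>\tau}(d_i-D_i)_+ . \tag{14}$$
The variable $X_i\in[0,n]$ has conditional mean $D_i$ and conditional variance at most $nD_i$. By Freedman's martingale inequality, with probability $1-n^{-\omega(1)}$,
$$\Big|\sum_{i>\tau}X_i-(m-m_\tau)\Big|\le\eta n^2p. \tag{15}$$

**Independence.** Let $d=\lceil(1+\varepsilon)np/2\rceil$. If the chain reaches zero, it never satisfies $d_i>pi+\eta np$, since it could not decrease afterwards. Each term $(d_i-D_i)_+$ is then at most $2\eta np$. So (14) and (15) give $\mu(n,d)\le(\frac12+O(\eta))n^2p$, which is false.

The chain therefore reaches zero with probability $n^{-\omega(1)}$. Otherwise it ends at $i=1$, where there are no stresses. Thus $s(n,d)=o(1)$. By (S2) and (S3), $\operatorname{gcr}\le d+1$ with high probability.

**Rigidity.** Let $d=\lfloor(1-\varepsilon)np/2\rfloor$. Stop as soon as $d_\tau=0$ or $d_\tau>D_\tau$. The last sum in (14) vanishes. Also $d_\tau\le\tau$, because $d_\tau\le D_{\tau+1}$ when $\tau<n$. If $d_\tau>D_\tau$, then
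$$\mu(\tau,d_\tau)\ge d_\tau(\tau-1)/2\ge m_\tau-O(\eta n^2p).$$
With (14) and (15), this gives $\mu(n,d)\ge m-O(\eta n^2p)$, which is false. So $\Pr(d_\tau>0)=n^{-\omega(1)}$. Taking expectations in (14),
$$s(n,d)\le\mathbb E\,m_\tau=m-\mu(n,d)+\mathbb E\,\mu(\tau,d_\tau)=m-\mu(n,d)+o(1).$$
The stress space always has dimension at least $m-\mu(n,d)$. By Markov's inequality equality holds with high probability, and the graph is $d$-rigid.

A $d$-rigid graph is globally rigid in $\mathbb R^{d-1}$ [14], and hence has $\operatorname{mlt}\ge d+1$ [3]. Since $\varepsilon$ is arbitrary, the theorem follows. ∎

## 7. Hardness: proof of Theorem 4

Let $H$ be a graph on $\{1,\dots,\nu\}$, $\nu\ge3$, with two vertices $s,t$ of degree one. Deciding whether $H$ has a Hamiltonian path from $s$ to $t$ is NP-hard. Put $\mathcal E=E(H)\cup\{\{s\},\{t\}\}$.

Construct $G$ as follows. Take vertices $a_i,b_i$ for $1\le i\le\nu$, and join all pairs among them except the pairs $a_ib_i$. For each $e\in\mathcal E$, add adjacent vertices $x_e,y_e$. For each $i\in e$, join $x_e$ to $a_i$ and $y_e$ to $b_i$. We claim that $\operatorname{ord}(G)\ge2\nu+2$ if and only if the path exists.

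Suppose the path exists. Relabel it as $1,\dots,\nu$, and put $e_0=\{1\}$, $e_\nu=\{\nu\}$ and $e_j=\{j,j+1\}$ for $0<j<\nu$. In $\bigoplus_{j=0}^\nu\mathbb R^2$, assign the vectors
$$x_{e_j}\mapsto(1,0)_j,\quad y_{e_j}\mapsto(1,1)_j,\quad a_i\mapsto(1,-1)_{i-1}+(1,-1)_i,\quad b_i\mapsto(0,1)_{i-1}-(0,1)_i,$$
and assign zero to all other vertices. This is a representation $u$ of rank $2\nu+2$.

Let $B\in W(u)$. The nonedges between different pairs $\{x_e,y_e\}$ make $B$ block diagonal. The nonedges $x_eb_i$ and $y_ea_i$ make each block scalar. The nonedges $a_ib_i$ make these scalars equal. So $u^Tu$ is extreme by (S1).

Conversely, let $X$ be extreme of rank at least $2\nu+2$. Put $Q_e=\{x_e,y_e\}$ and
$$X_e=X[V,Q_e]\,X[Q_e,Q_e]^+\,X[Q_e,V],$$
where $+$ denotes the pseudoinverse. There are no edges between different $Q_e$. So $X-\sum_eX_e$ is a positive semidefinite Schur complement, supported on the vertices $a_i,b_i$. Decompose it spectrally into rank one terms.

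Together with the nonzero $X_e$, which have rank at most two, these terms write $X$ as a sum of linearly independent positive semidefinite matrices. Each term vanishes on every nonedge other than the $a_ib_i$. Record its entries at those $\nu$ positions as a vector in $\mathbb R^\nu$. The vector of $X_e$ is supported on $e$.

These vectors sum to zero. By extremality, this is their only linear relation up to scale, so there are at most $\nu+1$ terms. The rank of $X$ forces exactly $\nu+1$ terms, all of the form $X_e$. Their vectors span $\mathbb R^\nu$ and sum to zero, so each $i$ lies in at least two of the selected sets $e$. In particular, $\{s\}$ and $\{t\}$ are selected.

The selected sets have total size $2\nu$, so each $i$ lies in exactly two. The selected edges therefore form a path from $s$ to $t$ together with disjoint cycles, covering all vertices. A cycle would give a second linear relation. Hence the path is Hamiltonian. ∎
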